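\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bH}{\mathbf H}
\newcommand{\D}{\mathrm D}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
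\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Crit}{\mathbf{Crit}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\id}{id}

\title[$K$-theoretic pullbacks for arbitrary exact Lagrangians]{$K$-theoretic pullbacks for arbitrary exact Lagrangians\\ on derived critical loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
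Let $\phi$ be a regular function on an Artin stack $B$, and let $M$ be an exact Lagrangian on its derived critical locus. We construct a pullback from the $K$-theory spectrum of matrix factorizations of $\phi$ to the $K$-theory of coherent sheaves on $M$, twisted by a canonical Clifford algebra. Only finite type conditions are imposed. The map $M\to B$ need not be Deligne--Mumford or quasi-projective, no global resolution or orientation is required, and $2$ is not inverted. The pullback satisfies base change and functoriality. In degree zero it refines the critical pullback of Cao--Toda--Zhao.

As applications, we obtain $K$-theoretic virtual classes on Artin stacks of sheaves on Calabi--Yau 4-folds, and on relative Hilbert stacks for which no global resolution is known.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(B,\phi)$ be a \emph{Landau--Ginzburg model}, that is, a smooth stack over $\C$ with a regular function. It has a category $\MF(B,\phi)$ of matrix factorizations, and a derived critical locus $\Crit(\phi)$, which is $(-1)$-shifted symplectic \cite{PTVV}. Joyce and Safronov \cite{JS} proposed that the former should behave like a Fukaya category of the latter. Lagrangians $M\to\Crit(\phi)$ occur as moduli spaces in gauged linear sigma models and in the Donaldson--Thomas theory of Calabi--Yau 4-folds.

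Cao, Toda and Zhao \cite[Thm.~1.1]{CTZ} attached to an exact Lagrangian a \emph{critical pullback}
\begin{equation}\label{eq:CTZ}
K_0(\cX,\phi_\cX)\longrightarrow G_0(M_\cl)[1/2]
\end{equation}
from a Grothendieck group of matrix factorizations to that of coherent sheaves on the classical truncation of $M$. They assume that
\begin{itemize}
\item $B$ has affine stabilizers, and $\phi$ is the pullback of a flat function $\phi_\cX$ along a flat map $\pi\colon B\to\cX$ to a smooth global quotient;
\item $M_\cl\to B$ is quasi-projective and Deligne--Mumford;
\item the relative cotangent complex has a global symmetric resolution $(V\to E\to V^\vee)$ on $M_\cl$;
\item the Lagrangian is oriented.
\end{itemize}
When $E$ has odd rank, their map is defined to be zero. Choa and Oh \cite{CO} gave a second construction. It applies to oriented Deligne--Mumford morphisms of even virtual dimension whose source has affine diagonal and the resolution property, and it also takes values in $G_0(M_\cl)[1/2]$.

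In this paper we construct critical pullbacks under none of these assumptions, with integer coefficients, and on all $K$-groups. In this generality the target carries a canonical twist. The twist can be removed after inverting $2$ for oriented schemes of even virtual dimension.

\subsection{Definition of critical pullbacks}

By \cite[Cor.~3.1.3]{Park2}, an exact Lagrangian on $\Crit(\phi)$ is the same as a morphism $f\colon M\to B$ with a \emph{$\phi$-locked $(-2)$-shifted symplectic form} (Setting~\ref{setting}). This notion also makes sense for singular $B$. The shifted tangent complex $W_f=\mathbb T_f[1]$ then has a non-degenerate quadratic form.

Locally, $W_f$ can be reduced to a quadratic vector bundle $E$. We show that the categories of $\Z/2$-graded coherent modules over the Clifford algebras $\Cl(E)$ glue to an abelian category $\cA(M,W_f)$, with a parity shift $\Pi$. Write $\K$ for the nonconnective $K$-theory spectrum, and put
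\[
\K(B,\phi)=\K(\MF(B,\phi)),\qquad
G(M,W_f)=\cofib\big(1+\Pi\colon \K(\cA(M,W_f))\to\K(\cA(M,W_f))\big).
\]
Thus $G_0(M,W_f)$ is the Grothendieck group of $\cA(M,W_f)$ modulo the relations $[\Pi Y]=-[Y]$.

\begin{theorem}[Definition~\ref{def:pullback}]\label{thm:main}
Let $B$ be a derived Artin stack of finite type, $\phi$ a regular function on $B$, and $f\colon M\to B$ a finitely presented morphism with a $\phi$-locked $(-2)$-shifted symplectic form. There is a canonical map of spectra, the critical pullback,
\[
f^!\colon\K(B,\phi)\longrightarrow G(M,W_f).
\]
It has the properties in Theorems~\ref{thm:intro-compare} and~\ref{thm:intro-funct}.
\end{theorem}

The domain is larger than that of \eqref{eq:CTZ} already in degree zero, because $\K_0(B,\phi)$ is the Grothendieck group of the \emph{idempotent completion} of $\MF(B,\phi)$. Its elements need not come from coherent sheaves on the zero locus of $\phi$.

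The construction has three steps. In \S\ref{sec:clifford} we prove a Morita theorem for Clifford algebras of quadratic \emph{complexes}, which defines $\cA(M,W_f)$ without any choice of charts. In \S\ref{sec:spinor} we use Koszul duality to define a spinor functor, from sheaves on the quadric cone in $W_f$ to Clifford modules, and we show that it is a Verdier localization. In \S\ref{sec:sp} we deform to the normal bundle. Critical $K$-theory has no specialization map in a general family \cite[Rmk.~4.10]{CTZ}. In this family, however, the special fibre has a bounded $t$-structure, and the deformation does not change $\Hom$ or $\mathrm{Ext}^1$ in its heart. The theorem of the heart then supplies the d\'evissage needed to specialize.

\subsection{Properties of critical pullbacks}

The next result relates $f^!$ to untwisted $K$-theory. A \emph{spinor object} is an object of $\cA(M,W_f)$ which is locally the spinor module of $\Cl(E)$.

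\begin{theorem}[\S\ref{sec:compare}]\label{thm:intro-compare}
Suppose that $W_f$ has even rank.
\begin{enumerate}
\item A global spinor object turns $f^!$ into a map $\K(B,\phi)\to G(M_\cl)$, with integer coefficients.
\item If $M_\cl$ is a scheme, $B_\cl$ is a $1$-stack and $f$ is oriented, then $f^!$ gives a canonical map $\K(B,\phi)\to G(M_\cl)[1/2]$. No quasi-projectivity, separatedness or global resolution is needed.
\item The map \eqref{eq:CTZ} factors through $f^!\circ\pi^*$. If $M_\cl$ is a scheme, it is the composite of $\pi^*$ with the degree zero part of the map in (2).
\end{enumerate}
\end{theorem}

\begin{theorem}[Proposition~\ref{prop:bc}, Theorem~\ref{thm:funct}]\label{thm:intro-funct}
Critical pullbacks commute with pullback along morphisms $B'\to B$ of finite Tor-amplitude, and with pushforward along proper ones.

Let $N\xleftarrow{e}L\xrightarrow{k}M$ be a $\phi$-locked Lagrangian correspondence between $h\colon N\to B$ and $g\colon M\to B$. If $k$ is quasi-smooth and $e_\cl$ is an isomorphism, then $h^!\simeq k^!\circ g^!$, where $k^!$ is the virtual pullback.
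\end{theorem}

\subsection{Applications}

Theorem~\ref{thm:main} gives virtual classes on Artin stacks of sheaves on Calabi--Yau 4-folds, with no stability condition (Corollary~\ref{cor:CY4}). It also applies to the relative Hilbert stacks of \cite[Ex.~2.6(2)]{CTZ}, for which the existence of a global resolution is left open there (Corollary~\ref{cor:Hilb}). Two small examples show that $f^!$ sees more than \eqref{eq:CTZ}. In odd virtual dimension it gives nonzero classes modulo $2$ (Example~\ref{ex:odd}). For a nodal cubic it surjects onto $\Z$, although the domain of \eqref{eq:CTZ} vanishes (Example~\ref{ex:node}).

\subsection*{Related works and future directions}

The plan of specializing to a quadric cone and then applying a spinor construction comes from \cite{PV,OT,Park1,CTZ,CO}. Locked forms, and the formulation of functoriality, are due to Park \cite{Park2}. Kuhn \cite{Ku} introduced spin structures on quadratic complexes and used them to lift the class of Oh--Thomas to a $2$-periodic complex. He also records a suggestion of Rozenblyum to approach spin structures through modules over derived Clifford algebras; \S\ref{sec:clifford} follows that suggestion. Such algebras were studied by Preygel \cite{Pre} and Vezzosi \cite{Vez}. Koszul duality for quadrics in vector spaces is classical \cite{BEH,Kap}. The cohomological counterpart of Theorem~\ref{thm:main} for Artin stacks is the Lagrangian class of Khan--Kinjo--Park--Safronov, announced in \cite{KKPS}.

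We do not construct a functor from $\MF(B,\phi)$ to $2$-periodic complexes on $M$, and we do not treat $(-1)$-shifted symplectic targets other than critical loci. We also leave aside the comparison with \cite{CO} and the extension of the gluing formulae of \cite{CTZ}.

\subsection*{Notations and conventions}

A \emph{stack} is a derived, possibly higher, Artin stack of finite type over $\C$. Here finite type means that it is locally almost of finite presentation, and that it and its iterated diagonals are quasi-compact. Proper morphisms are assumed to be Deligne--Mumford, so their pushforwards have finite cohomological dimension and satisfy base change. Categories are $\infty$-categories, functors are derived, and degrees are cohomological. We write $\Coh$ for bounded complexes with coherent cohomology, and $G(S)=\K(\Coh(S))$. Quotients and $K$-theory of large categories are formed in a larger universe. The equivariant versions of our results follow by applying them to quotient stacks.

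\section{Exact Lagrangians and critical $K$-theory}

\subsection{Setting of the paper}

For a perfect complex $W$ on a stack, put $\cN(W)=[\Tot(W)/\Gm]$, where linear functions have weight $1$. Let $\Theta=[\mathbb A^1/\Gm]$, with coordinate $t$ of weight $-1$.

Let $f\colon M\to B$ be a homotopically finitely presented morphism of stacks, and $W_f=\mathbb T_f[1]$. The \emph{deformation space} $\cD_f\to B\times\Theta$ is the Weil restriction of $M\times B\Gm$ along the divisor $\{t=0\}$ of $B\times\Theta$. By \cite[Thm.~A]{HKR} it is an Artin stack, and
\[
\cD_f|_{t\neq0}=B,\qquad \cD_f|_{t=0}=\cN(W_f).
\]
It is locally finitely presented over $B\times\Theta$ because $f$ is, and our quasi-compactness conditions hold because they hold on both strata. It is functorial in $M$ and commutes with base change in $B$.

\begin{setting}\label{setting}
We fix a stack $B$, a regular function $\phi$ on $B$, a morphism $f\colon M\to B$ as above, and a function $w$ of weight $2$ on $\cD_f$ with a homotopy $w|_{t\neq0}\simeq\phi$. We assume that $q=w|_{t=0}$ is a non-degenerate quadratic form on $W_f$.
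\end{setting}

Such a $w$ is a $\phi$-locked $(-2)$-shifted symplectic form in the sense of \cite{Park2}. For smooth $B$ it is equivalent to an exact Lagrangian $M\to\Crit(\phi)$ over $B$ \cite[Cor.~3.1.3]{Park2}. The data of \cite[Setting~2.5]{CTZ} are a special case.

\subsection{Critical $K$-theory}

Let $\iota\colon Z\to B$ be the derived zero locus of $\phi$. As in \cite{EP,Pre}, we describe matrix factorizations by the relative singularity category
\[
\MF(B,\phi)=\Coh(Z)/\langle\iota^*\Coh(B)\rangle,\qquad \K(B,\phi)=\K(\MF(B,\phi)),
\]
where $\langle-\rangle$ denotes the thick subcategory generated. If $B$ is a smooth $1$-stack with affine stabilizers, then $\langle\iota^*\Coh(B)\rangle=\Perf(Z)$ \cite[Lem.~4.2, 4.3]{CTZ}. So for the pair $(\cX,\phi_\cX)$ in \eqref{eq:CTZ} this is the usual category of matrix factorizations \cite[Prop.~3.5]{CTZ}, and there is a pullback $\pi^*\colon K_0(\cX,\phi_\cX)\to\K_0(B,\phi)$.

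We use the following facts about $\K$.
\begin{enumerate}
\item[(K1)] It is additive on cofibre sequences of exact functors, is invariant under idempotent completion, and takes Verdier quotients to cofibre sequences \cite{BGT}.
\item[(K2)] If a stable category has a bounded $t$-structure with Noetherian heart, then its $K$-theory is connective and equals that of the heart \cite{Bar,AGH}.
\end{enumerate}

\section{Clifford modules for quadratic complexes}\label{sec:clifford}

In this section we define the target of the critical pullback. Fix a stack $S$.

\subsection{Graded Clifford algebras}

We work with complexes $X=\bigoplus_{n\in\Z}X_n$ on $S$ graded by \emph{weight}. Signs depend only on the cohomological degree. The \emph{total degree} is the sum of the degree and the weight. Put
\[
\bH^m(X)_n=\mathcal H^{m-n}(X_n),\qquad (\Pi X)_n=X_{n+1}[-1].
\]
We write $X\le c$ if $\bH^m(X)=0$ for all $m>c$. The functor $\Pi$ preserves total degree.

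A \emph{quadratic complex} is a perfect complex $W$ with a section $q$ of $\Sym^2W^\vee$. It is \emph{non-degenerate} if the induced map $W\to W^\vee$ is an equivalence. An \emph{isometry} is a map of complexes, not necessarily invertible, with a homotopy between the forms. Give $W^\vee$ weight $1$ and define graded commutative algebras
\[
R_W=\Sym(W^\vee),\qquad A_W=R_W\otimes_{\cO_S[q]}\cO_S.
\]
The Chevalley--Eilenberg functor identifies Lie algebras in negative weights with non-counital cocommutative coalgebras in negative weights \cite[\S4]{FG}. The weight components of $A_W$ are perfect, so $A_W=C^\bullet(\fh_W)$ for a canonical Lie algebra $\fh_W$. The \emph{graded Clifford algebra} is $\Gamma_W=U(\fh_W)$. It is covariant for isometries and commutes with base change.

Locally these objects are explicit. Let $S=\Spec O$, with $O$ a commutative dg algebra in degrees $\le0$. A \emph{strict model} of $W$ is a dg module which is finitely generated projective after forgetting the differential, with a cocycle representing $q$. Then $A_W=R_W[\epsilon]$ with $d\epsilon=q$, and
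\[
\fh_W=W[-1]\oplus O\cdot u.
\]
Here $W[-1]$ has weight $-1$, and $u$ is central of degree $2$ and weight $-2$. Up to sign, the bracket on $W[-1]$ is $u$ times the bilinear form of $q$. In particular $\Gamma_W$ has weights $\le0$.

The centrality of $u$ is intrinsic. The loop group of $\mathbb A^1$ acts on the derived fibre $\{q=0\}$, and this gives an algebra map $\Gamma_W\otimes\cO_S[u]\to\Gamma_W$. Hence $u$ is a natural transformation $\Pi^2\to\id$ on graded $\Gamma_W$-modules.

\begin{definition}
Let $\Mod^-(W)$ be the category of graded $\Gamma_W$-modules $X$ with $X\le c$ for some $c$. Such a module is
\begin{itemize}
\item \emph{periodic} if $u\colon\Pi^2X\to X$ is an equivalence;
\item \emph{negligible} if, for each $m$, we have $\bH^m(X)_n=0$ for $n\gg0$;
\item \emph{tame} if, for each $m$, the map $u\colon\bH^m(X)_{n+2}\to\bH^m(X)_n$ is an isomorphism for $n\gg0$.
\end{itemize}
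Each class is a stable subcategory. We write $\D^-(S,W)$ for the category of periodic modules.
\end{definition}

\begin{example}\label{ex:bundle}
Let $W=E$ be a vector bundle. Then $\Gamma_E\le0$, so truncation in total degree defines a $t$-structure on $\D^-(S,E)$. Setting $u=1$ identifies its heart with the $\Z/2$-graded quasi-coherent modules over the usual Clifford algebra $\Cl(E)$ on $S_\cl$. The parity is the weight modulo $2$, and $\Pi$ is the parity shift.
\end{example}

\subsection{Reductions}

\begin{definition}\label{def:red}
Let $W$ and $W'$ be non-degenerate, and consider isometries
\[
W\xleftarrow{\ a\ }P\xrightarrow{\ b\ }W',\qquad I=\fib(b),\quad J=\cofib(a).
\]
They induce a pairing $I\otimes J\to\cO_S$. The diagram is \emph{Lagrangian} if this gives an equivalence $J\simeq I^\vee$. It is a \emph{reduction} of $W$ to $W'$ if moreover $J$ lies in degrees $\le-1$.
\end{definition}

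A symmetric resolution $W=(V\to E\to V^\vee)$ in degrees $-1,0,1$ is a reduction to $E$, with $P=(E\to V^\vee)$ and $I=V^\vee[-1]$.

\begin{lemma}\label{lem:local}
If $S$ is affine, every non-degenerate $W$ has a reduction to a vector bundle.
\end{lemma}

\begin{proof}
In a strict model, let $I\subset W$ be the dg submodule generated by the generators of positive degree. Then $I^\vee$ lies in degrees $\le-1$ and $W/I$ is connective. Since $H^0(\Sym^2I^\vee)=0$, we may choose a nullhomotopy of $q|_I$. Put $P=\fib(W\to I^\vee)$ and $E=\cofib(I\to P)$. By algebraic surgery \cite[\S2.4]{CDH}, the form on $P$ descends to a non-degenerate form on $E$, and $W\leftarrow P\to E$ is Lagrangian. The complex $E\simeq\fib(W/I\to I^\vee)$ is perfect, connective and self-dual. Hence it is a vector bundle.
\end{proof}

\subsection{Morita invariance}

For a reduction, let $a^*$ and $b^*$ denote restriction of modules to $\Gamma_P$, and let $b_*$ be the right adjoint of $b^*$. Define
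\[
\rho=b_*a^*,\qquad \Phi(Y)=\Gamma_W\otimes_{\Gamma_P}b^*Y.
\]
Then $\Phi$ is left adjoint to $\rho$. The following is an analogue of the Stone--von Neumann theorem, in which $\Phi(Y)$ is the Fock module.

\begin{theorem}\label{thm:morita}
The functor $\rho$ sends $\Mod^-(W)$ to $\Mod^-(W')$, commutes there with base change in $S$, and preserves periodic and negligible modules. It restricts to an equivalence
\[
\rho\colon\D^-(S,W)\xrightarrow{\ \sim\ }\D^-(S,W')
\]
with inverse $\Phi$. For periodic $X$, we have $X\le c$ if and only if $\rho X\le c$.
\end{theorem}

\begin{proof}
It suffices to treat $S=\Spec O$, since compatibility with base change then lets everything descend.

\emph{Step 1: strict models.} Choose strict models of $W'$, $I$ and $J$, with $I^\vee$ and $J$ generated in degrees $\le-1$. Represent $P$ and then $W$ by mapping cones. Then $b$ is surjective with kernel $I$, and $a$ is injective with cokernel $J$. Pull back a strict form from $W'$ to $P$. The map $\Sym^2P\to\Sym^2W$ is a cofibration, so by homotopy extension we may choose the form on $W$ to restrict strictly to that on $P$. We obtain
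\[
\fh_P\subset\fh_W,\qquad \fh_{W'}=\fh_P/\fz,\qquad \fz=I[-1],
\]
with $\fz$ central in $\fh_P$.

\emph{Step 2: estimates.} As a complex,
\begin{equation}\label{eq:CE}
b_*X=C^\bullet(\fz,X)=\prod_{p\ge0}\Sym^p(I^\vee)\otimes X,
\end{equation}
with its complete decreasing filtration by $p$. Here $I^\vee$ has weight $1$. Let $r$ bound the number of its generators of degree $-1$. These are odd and have total degree $0$. All other generators have negative total degree. Hence
\begin{equation}\label{eq:est1}
\Sym^p(I^\vee)\le-\max(p-r,0).
\end{equation}
It follows that $C^\bullet(\fz,-)$ preserves the condition $X\le c$, and that for such $X$ only finitely many $p$ contribute to each $\bH^m$. This proves the first sentence of the theorem.

By the Poincar\'e--Birkhoff--Witt theorem, $\Phi Y$ has an exhaustive filtration $\Phi_0\subset\Phi_1\subset\cdots$ with
\begin{equation}\label{eq:est2}
\Phi_j/\Phi_{j-1}=\Sym^j(J[-1])\otimes Y,\qquad \Sym^j(J[-1])\le-j,
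\end{equation}
where $\Phi_j=0$ for $j<0$. Thus $\Phi$ also preserves the condition $Y\le c$, and it preserves periodicity. Since $\fz$ kills $Y$ and all brackets lie in $Ou$, we have $\fz\,\Phi_j\subset\Phi_{j-1}$.

\emph{Step 3: the unit.} Let $Y\le c$ be periodic. Replacing $Y$ by $Y[u^{-1}]$, we may assume that $u$ is strictly invertible. In $C=C^\bullet(\fz,\Phi Y)$ consider the subcomplexes
\[
C_m=\bigoplus_{p=0}^m\Sym^p(I^\vee)\otimes\Phi_{m-p}.
\]
The unit is the inclusion of $C_0=Y$. The quotient
\[
C_m/C_{m-1}=\bigoplus_{p+j=m}\Sym^p(I^\vee)\otimes\Sym^j(J[-1])\otimes Y
\]
carries the Koszul differential of $u$ times the map $J\to I^\vee$. This map is a homotopy equivalence. So $C_m/C_{m-1}$ is the tensor product of $Y$ with the $m$-th symmetric power of a contractible $O[u^{\pm1}]$-module, and it is acyclic for $m>0$.

On the other hand, $C/C_m$ has a complete filtration with pieces $\Sym^p(I^\vee)\otimes(\Phi Y/\Phi_{m-p})$. By \eqref{eq:est1} and \eqref{eq:est2}, their total degrees are at most
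\[
c-\max(p-r,0)-\max(m-p+1,0)\le c+r-m-1.
\]
Hence $C/C_0\simeq C/C_m\le c+r-m-1$ for every $m$. So $Y\to\rho\Phi Y$ is an equivalence.

\emph{Step 4: conservativity.} Let $X\le c$ with $\rho X=0$. Put $\Sigma=U(\fz)=\Sym(\fz)$, so that $\RHom_\Sigma(O,X)=0$ in all weights. The module $\Sigma/\Sigma^{\ge n}$ is a finite extension of perfect $O$-modules with trivial action. Therefore $\RHom_\Sigma(\Sigma/\Sigma^{\ge n},X)=0$, and
\[
X\simeq\RHom_\Sigma(\Sigma^{\ge n},X)=C^\bullet\Big(\fz,\ \prod_{j\ge n}\Sym^j(I^\vee[1])\otimes X\Big).
\]
Since $\Sym^j(I^\vee[1])\le-j$, Step 2 gives $X\le c-n$ for every $n$. Thus $X=0$.

By Step 3 and the triangle identity, $\rho$ inverts the counit. By Step 4 the counit is an equivalence. The last assertion follows because both functors preserve upper bounds.
\end{proof}

\subsection{Twisted coherent sheaves}\label{sec:twisted}

Let $W$ be non-degenerate. Over an affine $U$ smooth over $S$, Lemma~\ref{lem:local} and Theorem~\ref{thm:morita} transport the $t$-structure of Example~\ref{ex:bundle} to $\D^-(U,W)$. Its connective part is $\{X\le0\}$, so it does not depend on the reduction. Neither does the class of coherent Clifford modules, since these are the Noetherian objects of the heart. Smooth pullbacks are $t$-exact, so we obtain a $t$-structure on $\D^-(S,W)$.

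\begin{definition}
Let $\D^b(S,W)\subset\D^-(S,W)$ consist of the objects which are bounded for this $t$-structure and have coherent cohomology objects. Let $\cA(S,W)$ be its heart. Define
\[
G(S,W)=\cofib\big(1+\Pi\colon\K(\D^b(S,W))\to\K(\D^b(S,W))\big).
\]
\end{definition}

The category $\cA(S,W)$ is Noetherian, so by (K2) this agrees with the definition in the introduction.

For $l\colon S'\to S$, the functors $l^*$ and $l_*$ commute with $\rho$, the latter by adjunction. For a vector bundle $E$, a periodic module lies in $\D^b(S,E)$ exactly when each weight component lies in $\Coh(S)$. Hence $l^*$ preserves $\D^b$ if $l$ has finite Tor-amplitude, and $l_*$ does so if $l$ is proper. By Example~\ref{ex:bundle}, pushforward along $S_\cl\to S$ is an equivalence on hearts. Thus $G(S,W)=G(S_\cl,W|_{S_\cl})$.

\section{Spinor functors}\label{sec:spinor}

Let $\iota\colon\cQ(W)\to\cN(W)$ be the derived zero locus of $q$. In this section we pass from sheaves on $\cQ(W)$ to Clifford modules.

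A reduction induces maps $\cQ(W)\xleftarrow{a}\cQ(P)\xrightarrow{b}\cQ(W')$. The map $a$ is a base change of the zero section of $\Tot(J)$, so it is smooth and surjective. The map $b$ is a base change of the zero section of $\Tot(I[1])$, which is affine over $S$. So $b$ is a closed immersion.

\subsection{Koszul duality}

Let $\Mod_+(W)$ be the category of graded $\Gamma_W$-modules whose weights are bounded below.

\begin{prop}\label{prop:koszul}
For every quadratic complex $W$ there is a canonical fully faithful exact functor
\[
\Mod_+(W)\hookrightarrow\QCoh(\cQ(W))
\]
whose image contains $\Coh(\cQ(W))$. It takes restriction along an isometry to pullback, and it commutes with $\Pi$ and with base change in $S$. It also commutes with $l_*$ for proper $l\colon S'\to S$, and with $b_*$ for a reduction.
\end{prop}

\begin{proof}
The functors below commute with base change, so we may assume $S=\Spec O$.

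\emph{Step 1: from $\Gamma_W$-modules to $A_W$-modules.} As $A_W=\RHom_{\Gamma_W}(O,O)$, the functor $\kappa=O\otimes_{A_W}(-)$ is left adjoint to $C^\bullet(\fh_W,-)$. On modules with weights bounded below they are given, in a strict model, by the twisted tensor products
\begin{equation}\label{eq:kappa}
\kappa(\cG)=\Gamma_W^*\otimes\cG,\qquad C^\bullet(\fh_W,X)=A_W\otimes X,
\end{equation}
where $\Gamma_W^*$ is the graded dual. Both preserve lower bounds on weights and leave the lowest weight component unchanged. In particular both are conservative. The unit is an equivalence if $\cG$ has a single weight, since $A_W\otimes\Gamma_W^*$ resolves $O$. It is then an equivalence in general, because only finitely many steps of the weight filtration of $\cG$ affect a given weight.

So $\kappa$ identifies $A_W$-modules with weights bounded below with $\Mod_+(W)$. It takes extension of scalars along $A_W\to A_P$ to restriction along $\Gamma_P\to\Gamma_W$.

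\emph{Step 2: from $A_W$-modules to sheaves.} Let $\Mod_{\ge0}(A_W)$ be the category of graded modules in weights $\ge0$. Extension of scalars defines
\[
\gamma_W\colon\Mod_{\ge0}(A_W)\to\QCoh(\cQ(W)).
\]
If $W^\vee$ is connective, then $\cQ(W)=[\Spec A_W/\Gm]$ and $\gamma_W$ is fully faithful.

Call an isometry $a\colon P\to W$ a \emph{chart} if $P^\vee$ is connective and $J=\cofib(a)$ lies in degrees $\le-1$. Charts exist: take the submodule on the generators of degree $\ge0$. We claim that $\gamma_W$ is always fully faithful, and that a sheaf $\cG$ lies in its image exactly when the $A_P$-module $a^*\cG$ has weights $\ge0$.

Let $P_\bullet$ be the \v Cech nerve of $a$. Then $\cQ(P_\bullet)$ is the \v Cech nerve of the smooth cover $\cQ(P)\to\cQ(W)$, and $A_{P_\bullet}$ is that of $A_W\to A_P$. We have
\begin{equation}\label{eq:descent}
\QCoh(\cQ(W))=\lim\QCoh(\cQ(P_\bullet)),\qquad \Mod_{\ge0}(A_W)=\lim\Mod_{\ge0}(A_{P_\bullet}).
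\end{equation}
The first equality is smooth descent. For the second, work modulo weights $>n$. The fibre of $A_W\to A_P$ has positive weights, so its $(n+1)$-st tensor power over $A_W$ vanishes there. Modules descend along any map of commutative algebras with tensor-nilpotent fibre \cite[Prop.~3.22, 3.27]{Mat}. Taking the limit over $n$ gives the second equality.

Now $P_k\simeq P\oplus J[-1]^{\oplus k}$. If $W^\vee$ lies in degrees $\le m$, then every $P_k^\vee$ lies in degrees $\le\max(m-1,0)$. By induction on $m$, each $\gamma_{P_k}$ is fully faithful. The claim then follows from \eqref{eq:descent}.

Shifting weights, we obtain the embedding of $\Mod_+(W)$. If $\cG$ is coherent, so is $a^*\cG$, and its weights are bounded below. So $\cG$ lies in the image.

\emph{Step 3: pushforwards.} The pullback of a chart along $b$ or $l$ is a chart. By base change and the description of the image, the pushforwards $b_*$ and $l_*$ of sheaves preserve the image. The functors of the same names on modules preserve $\Mod_+$; for $b_*$ use \eqref{eq:CE}. On both sides they are right adjoint to $b^*$ and $l^*$, so they agree.
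\end{proof}

\subsection{Definition of the spinor functor}

For a tame module $X$ put
\[
TX=\lim\big(\cdots\xrightarrow{u}\Pi^4X\xrightarrow{u}\Pi^2X\xrightarrow{u}X\big).
\]
On each $\bH^m(-)_n$ this tower is eventually constant, so the limit can be computed locally on $S$. It follows that $TX$ is periodic and that $TX\to X$ has negligible cone. Moreover $TX=0$ if and only if $X$ is negligible.

\begin{lemma}\label{lem:T}
Let $\Xi$ be an exact functor between categories of the form $\Mod^-$ which preserves periodic and negligible modules. Then $\Xi$ preserves tame modules, and $T\Xi\simeq\Xi T$ on them.
\end{lemma}

\begin{proof}
The map $\Xi TX\to\Xi X$ has periodic source and negligible cone. So $\Xi X$ is tame, and both maps $T\Xi X\leftarrow T\Xi TX\to\Xi TX$ are equivalences.
\end{proof}

\begin{definition}
Let $W$ be non-degenerate. Let $\cE(W)$ be the category of tame modules $X\in\Mod_+(W)$ with $TX\in\D^b(S,W)$. By Proposition~\ref{prop:koszul} we regard it as a full stable subcategory of $\QCoh(\cQ(W))$. The \emph{spinor functor} is
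\[
\Psi=T\colon\cE(W)\longrightarrow\D^b(S,W).
\]
\end{definition}

\begin{theorem}\label{thm:spinor}
The spinor functor has the following properties.
\begin{enumerate}
\item The functors $l^*$ for $l$ of finite Tor-amplitude, $l_*$ for $l$ proper, and $b_*a^*$ for a reduction all preserve the categories $\cE$. Moreover $\Psi l^*\simeq l^*\Psi$, $\Psi l_*\simeq l_*\Psi$ and $\Psi b_*a^*\simeq\rho\Psi$.
\item It induces an equivalence $\cE(W)/\ker\Psi\simeq\D^b(S,W)$.
\item The category $\cE(W)$ contains $\Coh(\cQ(W))$.
\item We have $\Psi(\iota^*\cF)=0$ for every $\cF\in\Coh(\cN(W))$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The functors $l^*$ and $l_*$ act weight by weight and raise upper bounds on degrees by a bounded amount. So they preserve periodic and negligible modules. The same holds for $\rho$ by Theorem~\ref{thm:morita}. Now apply Lemma~\ref{lem:T}, Proposition~\ref{prop:koszul} and \S\ref{sec:twisted}.

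(2) Since $\Gamma_W$ has weights $\le0$, every module $X$ has a functorial quotient $X_{\ge0}$, obtained by discarding the negative weights. If $Y\in\D^b(S,W)$, then $Y\to Y_{\ge0}$ has negligible fibre. So $Y_{\ge0}\in\cE(W)$ and $\Psi(Y_{\ge0})\simeq Y$. If $X\in\cE(W)$, the natural maps $X\to X_{\ge0}\leftarrow(\Psi X)_{\ge0}$ in $\cE(W)$ have negligible cones. Hence $Y\mapsto Y_{\ge0}$ is an inverse to $\Psi$ on the quotient.

(3), (4) These statements are local. Let $S=\Spec O$ and choose a reduction $W\leftarrow P\to E$ to a vector bundle. Then $P^\vee$ is connective, $H^0(R_E)\to H^0(R_P)$ is surjective, and $O\otimes_{R_E}R_P=\Sym(I^\vee)$.

Let $\cF$ be a bounded coherent graded $R_P$-module. We first show that $O\otimes_{R_P}\cF$ is negligible. The Koszul complex $\cF'=O\otimes_{R_E}\cF$ has finitely many nonzero weight components, each in $\Coh(S)$. By the weight filtration of $\cF'$, the complex
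\[
O\otimes_{R_P}\cF=O\otimes_{\Sym(I^\vee)}\cF'
\]
is a finite extension of the complexes $\Sym(I^\vee[1])\otimes\cF'_n$. These are negligible, because $\Sym^j(I^\vee[1])$ has weight $j$ and total degree $\le-j$.

Now let $X\in\Mod_+(W)$ correspond to a coherent complex on $\cQ(W)$, and let $\cG$ be the pullback of that complex to $\cQ(P)$. As a $\Gamma_P$-module, $X=\Gamma_P^*\otimes\cG$ by \eqref{eq:kappa}. The element $u$ acts surjectively on $\Gamma_P^*$, with kernel $\Sym(P^\vee[1])$. This gives a fibre sequence
\begin{equation}\label{eq:u}
O\otimes_{R_P}\cG\longrightarrow X\xrightarrow{\ u\ }\Pi^{-2}X.
\end{equation}
Its first term is negligible. Induction on the weight shows that $X\le c$ for some $c$, and then that $X$ is tame.

By Lemma~\ref{lem:T}, $\rho TX=T(\Gamma_E^*\otimes\cG)$. In the sequence \eqref{eq:u} for $E$, the first term has finitely many nonzero weight components, each in $\Coh(S)$. So every weight component of $\rho TX$ lies in $\Coh(S)$. This proves (3).

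In the situation of (4), we have $\cG=A_P\otimes_{R_P}a^*\cF$. Then $X=O\otimes_{R_P}a^*\cF$ is itself negligible.
\end{proof}

\begin{example}\label{ex:explicit}
Let $S$ be classical, $E$ a quadratic bundle, and $\cG=\bigoplus\cG_n$ a graded coherent sheaf on $\{q=0\}\subset E$. The trace form identifies $\Cl(E)^\vee$ with $\Cl(E)$ as a graded bimodule. So by \eqref{eq:kappa}, $\Psi(\cG)$ is the complex of Clifford modules
\[
\cdots\to\Pi^n\Cl(E)\otimes\cG_n\to\Pi^{n+1}\Cl(E)\otimes\cG_{n+1}\to\cdots,
\]
with $\cG_n$ in degree $n$. Up to nonzero scalars, the differential is right multiplication by the tautological section. In $G_0(S,E)$ the signs coming from the degree and from $\Pi^n$ cancel. Hence $[\Psi(\cG)]$ is the class of the total cohomology of $\Cl(E)\otimes\cG$, with parity taken from $\Cl(E)$.
\end{example}

\section{Specialization to the normal bundle in critical $K$-theory}\label{sec:sp}

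We work in Setting~\ref{setting}, and write $W=W_f$ and $\cT=\D^b(M,W)$.

\subsection{D\'evissage along the special fibre}

Let $\cZ$ be the derived zero locus of $w$ in $\cD_f$. We use $\iota$ for its inclusion as well. Its two strata are
\[
\cQ(W)\xrightarrow{\ i\ }\cZ\xleftarrow{\ j\ }Z.
\]
The map $i$ is the derived zero locus of the function $t$, which has weight $-1$. So for $x\in\QCoh(\cQ(W))$ there is a natural cofibre sequence
\begin{equation}\label{eq:triangle}
\Pi x[2]\longrightarrow i^*i_*x\longrightarrow x,
\end{equation}
whose second map is the counit. Define
\[
\widetilde\cE=\{\cG\in\QCoh(\cZ): i^*\cG\in\cE(W)\},\qquad \cC=\widetilde\cE/\ker(\Psi i^*).
\]
By Theorem~\ref{thm:spinor}(3), $\widetilde\cE$ contains $\Coh(\cZ)$. By \eqref{eq:triangle}, $i_*$ maps $\cE(W)$ into $\widetilde\cE$ and $\ker\Psi$ into $\ker(\Psi i^*)$. So the adjunction between $i^*$ and $i_*$ passes to the quotients. By Theorem~\ref{thm:spinor}(2) it becomes an adjunction
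\[
i^*\colon\cC\rightleftarrows\cT\colon i_*,
\]
for which \eqref{eq:triangle} still holds. Let $\cC_0\subset\cC$ be the full stable subcategory generated by the image of $i_*$.

\begin{prop}\label{prop:devissage}
The map $i_*\colon\K(\cT)\to\K(\cC_0)$ is an equivalence.
\end{prop}

\begin{proof}
Let $x,y\in\cA=\cA(M,W)$. Adjunction and \eqref{eq:triangle} give an exact sequence
\[
\Hom_\cT(\Pi x,y[n-3])\to\Hom_\cT(x,y[n])\xrightarrow{i_*}\Hom_\cC(i_*x,i_*y[n])\to\Hom_\cT(\Pi x,y[n-2]).
\]
Since $\Pi x\in\cA$, the outer terms vanish for $n\le1$. Thus $i_*$ is fully faithful on $\cA$, and $i_*\cA$ has no negative Ext groups and is closed under extensions. The cone of a morphism $i_*\alpha$ in $i_*\cA$ is an extension of $i_*\operatorname{coker}\alpha$ by $i_*\ker\alpha[1]$.

These conditions say that $i_*\cA$ is an admissible abelian subcategory closed under extensions. Such a subcategory is the heart of a bounded $t$-structure on the stable subcategory it generates \cite[1.3.13, 1.3.14]{BBD}. So $i_*\colon\cT\to\cC_0$ is $t$-exact and is an equivalence on hearts. We conclude by (K2).
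\end{proof}

\subsection{The specialization functor}

\begin{prop}\label{prop:sp}
The functor $\Coh(\cZ)\to\cC/\cC_0$ factors uniquely through $j^*\colon\Coh(\cZ)\to\MF(B,\phi)$. This defines an exact functor
\[
\sigma\colon\MF(B,\phi)\longrightarrow\cC/\cC_0.
\]
\end{prop}

\begin{proof}
We recall why $j^*\colon\Coh(\cZ)\to\Coh(Z)$ is a Verdier quotient. Its kernel consists of the complexes with $t$-power torsion cohomology, so it is generated by $i_*\Coh(\cQ(W))$. For coherent $\cG$, the complex $j_*j^*\cG$ is the colimit of weight shifts of $\cG$ along $t$. By quasi-compactness, maps out of a coherent complex commute with this uniformly bounded colimit. So $j^*$ is fully faithful on the quotient by its kernel.

A coherent sheaf on $Z$ extends to $\cZ$: regard it as a sheaf on $B$, pull back along $\cZ\to B$, and take $\mathcal H^0$. Hence $j^*$ is essentially surjective. The same argument applies to $\Coh(\cD_f)\to\Coh(B)$.

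The functor to $\cC/\cC_0$ kills $i_*\Coh(\cQ(W))$, so it factors through $\Coh(Z)$. Let $\cF\in\Coh(B)$, and choose an extension $\overline\cF\in\Coh(\cD_f)$. Then $\iota^*\overline\cF$ extends $\iota^*\cF$, and
\[
\Psi(i^*\iota^*\overline\cF)=\Psi(\iota^*(\overline\cF|_{t=0}))=0
\]
by Theorem~\ref{thm:spinor}(4). So $\iota^*\overline\cF$ is zero in $\cC$. The kernel of an exact functor is thick, so all of $\langle\iota^*\Coh(B)\rangle$ is killed.
\end{proof}

\section{Critical pullbacks}

\subsection{Definition}

By (K1) and Proposition~\ref{prop:devissage}, the top row below is a cofibre sequence. By \eqref{eq:triangle} and additivity, the left square commutes through a canonical homotopy. This induces the right vertical map:
\begin{equation}\label{eq:rows}
\begin{array}{ccccc}
\K(\cT)&\xrightarrow{\ \ i_*\ \ }&\K(\cC)&\longrightarrow&\K(\cC/\cC_0)\\[2pt]
\big\Vert&&\big\downarrow{\scriptstyle i^*}&&\big\downarrow\\[2pt]
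\K(\cT)&\xrightarrow{\ 1+\Pi\ }&\K(\cT)&\longrightarrow&G(M,W_f).
\end{array}
\end{equation}

\begin{definition}\label{def:pullback}
The \emph{critical pullback} is the composite
\[
f^!\colon\K(B,\phi)\xrightarrow{\ \sigma\ }\K(\cC/\cC_0)\longrightarrow G(M,W_f).
\]
\end{definition}

No choice has been made, and this is the map of Theorem~\ref{thm:main}. By construction, if $\overline\cF\in\Coh(\cZ)$ extends $\cF\in\Coh(Z)$, then
\begin{equation}\label{eq:formula}
f^![\cF]=[\Psi(i^*\overline\cF)]\in G_0(M,W_f).
\end{equation}

\subsection{Properties of critical pullbacks}

Consider two instances of Setting~\ref{setting}, marked by subscripts $1$ and $2$. Let $\cZ_1\xleftarrow{\alpha}\cZ'\xrightarrow{\beta}\cZ_2$ be maps over $\Theta$, with $\alpha$ of finite Tor-amplitude and $\beta$ proper. Put $\Xi=\beta_*\alpha^*$. Let $\Xi_0$ and $\Xi_\eta$ be the corresponding functors over $t=0$ and $t\neq0$.

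\begin{lemma}\label{lem:natural}
Suppose that $\Xi_\eta$ descends to the categories $\MF$. Suppose also that $\Xi_0$ maps $\cE(W_{f_1})$ to $\cE(W_{f_2})$, with $\Psi\Xi_0\simeq\xi\Psi$ for an exact functor $\xi\colon\cT_1\to\cT_2$. Then $f_2^!\circ\Xi_\eta\simeq\xi\circ f_1^!$.
\end{lemma}

\begin{proof}
The functor $\Xi$ preserves $\Coh$. By base change it commutes with $j^*$ and with the adjunction $(i^*,i_*)$. It therefore commutes with the sequence \eqref{eq:triangle}, which comes from the Koszul resolution of the origin in $\Theta$. By the hypothesis on $\Xi_0$, it preserves $\widetilde\cE$ and $\ker(\Psi i^*)$. So it induces a map between the two diagrams \eqref{eq:rows}. It commutes with $\sigma$ by the uniqueness in Proposition~\ref{prop:sp}.
\end{proof}

\subsubsection{Bivariance}

\begin{prop}\label{prop:bc}
Let $l\colon B'\to B$ be a morphism of stacks. Let $f'\colon M'\to B'$ be the base change of $f$ and its locked form, and $l_M\colon M'\to M$ the projection.
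\begin{enumerate}
\item If $l$ has finite Tor-amplitude, then $f'^!\circ l^*\simeq l_M^*\circ f^!$.
\item If $l$ is proper, then $f^!\circ l_*\simeq l_{M*}\circ f'^!$.
\end{enumerate}
\end{prop}

\begin{proof}
The zero locus in $\cD_{f'}$ is $\cZ\times_BB'$, with special fibre $\cQ(W_f)\times_MM'$. Take for $\Xi$ the pullback or the pushforward along its projection to $\cZ$. Both commute with $\iota^*$, so $\Xi_\eta$ descends to $\MF$. Now apply Theorem~\ref{thm:spinor}(1) and Lemma~\ref{lem:natural}.
\end{proof}

\subsubsection{Functoriality}

Let $g\colon M\to B$ and $h\colon N\to B$ be as in Setting~\ref{setting}, for the same $\phi$. Following \cite{Park2}, a \emph{$\phi$-locked Lagrangian correspondence} is a diagram $N\xleftarrow{e}L\xrightarrow{k}M$ of finitely presented stacks over $B$, with a homotopy between the pullbacks of $w_g$ and $w_h$ to the deformation space $\cD_{L/B}$. The homotopy must respect the identifications with $\phi$, and the induced diagram
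\begin{equation}\label{eq:lagcorr}
k^*W_g\longleftarrow\mathbb T_{L/B}[1]\longrightarrow e^*W_h
\end{equation}
must be Lagrangian.

In \eqref{eq:lagcorr} we have $J=\mathbb T_k[2]$ and $I=\mathbb T_e[1]$. Suppose that $k$ is quasi-smooth and $e_\cl$ is an isomorphism. Then \eqref{eq:lagcorr} is a reduction. The functor $e_*\rho\,k^*$ defines the \emph{virtual pullback}
\[
k^!\colon G(M,W_g)\longrightarrow G(N,W_h).
\]
It is the derived pullback $k^*$, followed by the identification of the two twists on $L_\cl=N_\cl$.

\begin{theorem}\label{thm:funct}
In this situation, $h^!\simeq k^!\circ g^!$ as maps of spectra.
\end{theorem}

\begin{proof}
Consider the maps $\cD_g\xleftarrow{\alpha}\cD_{L/B}\xrightarrow{\beta}\cD_h$. Both are the identity of $B$ over $t\neq0$.

Over $t=0$, the map $\alpha$ is the smooth map $\cN(\mathbb T_{L/B}[1])\to\cN(k^*W_g)$ followed by a base change of $k$. The amplitude of a perfect cotangent complex can be tested at points. So $\alpha$ is quasi-smooth, and in particular it has finite Tor-amplitude.

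We claim that $\beta$ is a closed immersion. Let $U\to\cD_h$ be a map from an affine derived scheme, and let $U_0\subset U$ be the derived zero locus of $t$. The base change of $\beta$ to $U$ is the Weil restriction of $L\times_NU_0\to U_0$ along $U_0\to U$. The map $L\times_NU_0\to U_0$ is an isomorphism on classical truncations. Its cotangent complex is a pullback of $\mathbb L_e\simeq J[1]$, which lies in degrees $\le-2$. By \cite[Cor.~7.4.3.2]{Lu}, the corresponding map of algebras has $2$-connective cofibre, so it is obtained by attaching cells of dimension $\ge2$.

Thus $L\times_NU_0\to U_0$ is the limit of a tower of base changes of zero sections of $\Tot_{U_0}(\cO[-d])$, with $d\ge1$. Weil restriction preserves limits, and it takes this total space to $\Tot_U(\cO_{U_0}[-d])$. The dual of $\cO_{U_0}[-d]$ on $U$ is connective. So $\Tot_U(\cO_{U_0}[-d])$ is affine over $U$, and its zero section is a closed immersion. This proves the claim.

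The given homotopy lets us restrict $\alpha$ and $\beta$ to the zero loci of the functions $w$. For $\Xi=\beta_*\alpha^*$ we then have $\Xi_\eta=\id$ and $\Xi_0=e_*\,b_*a^*\,k^*$. Theorem~\ref{thm:spinor}(1) gives $\Psi\Xi_0\simeq e_*\rho\,k^*\Psi$, and Lemma~\ref{lem:natural} finishes the proof.
\end{proof}

\section{Orientations and comparison}\label{sec:compare}

In this section we prove Theorem~\ref{thm:intro-compare}. Let $S$ be a classical stack and $W$ a non-degenerate quadratic complex of even rank.

\subsection{Spinor objects}

An object $Y\in\cA(S,W)$ is a \emph{spinor object} if, locally on $S$, the functor $(\cF_0,\cF_1)\mapsto\cF_0\otimes Y\oplus\cF_1\otimes\Pi Y$ is an equivalence from pairs of coherent sheaves to $\cA(S,W)$. For a bundle $E$ with a maximal isotropic subbundle $\Lambda$, an example is $\Cl(E)/\Cl(E)\Lambda$. So spinor objects exist locally. Any two differ locally by a line bundle and possibly by $\Pi$.

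An \emph{orientation} is a locally constant choice of one of these two classes, whose members are called \emph{positive}. It splits $\cA(S,W)$ as $\cA^+\times\Pi\cA^+$, where $\cA^+$ consists locally of the objects $\cF\otimes Y$ with $Y$ positive. Using $u\colon\Pi^2\simeq\id$, the map $1+\Pi$ becomes the $2\times2$ matrix with all entries $1$. The difference of the two coordinates therefore defines a map
\begin{equation}\label{eq:plus}
G(S,W)\longrightarrow\K(\cA^+),
\end{equation}
which is an isomorphism on $\pi_0$. A global spinor object determines an orientation and identifies $\cA^+$ with coherent sheaves on $S$. This proves Theorem~\ref{thm:intro-compare}(1).

For the rest of the section, $W$ has Tor-amplitude $[-1,1]$. This holds for $W_f$ when $f$ is Deligne--Mumford, in particular in parts (2) and (3) of the theorem.

An orientation in the sense of \cite{OT,CTZ} orients the bundle $E$ of every local symmetric resolution, compatibly with isotropic reduction \cite[\S4]{OT}. It thus selects the \emph{positive} maximal isotropic subspaces $\Lambda\subset E$. Call a spinor module $Y$ of $\Cl(E)$ positive if $Y/\Lambda Y$ is even for positive $\Lambda$.

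This does not depend on the resolution. Indeed, over a closed point we may take $\Lambda$ to contain the image of $V$. Its positivity then depends only on its image $\Lambda_0\subset H^0(W)$. By \eqref{eq:est2} we have $\bH^0(\Phi Y)=Y/VY$, so $Y/\Lambda Y$ is the space of $\Lambda_0$-coinvariants of $\bH^0(\Phi Y)$. Hence we obtain an orientation in the sense above.

\subsection{Removing the twist on a scheme}

The antipode of $\Gamma_W=U(\fh_W)$ turns left modules into right modules. For periodic $X$ and $X'$, let $\langle X,X'\rangle$ be the sum of the components of weights $0$ and $1$ of $X\otimes_{\Gamma_W}X'$, graded by total degree. In a symmetric resolution we have
\begin{equation}\label{eq:pairing}
\langle\Phi Y,\Phi Y'\rangle\simeq(Y\otimes_{\Cl(E)}Y')\otimes\det V^\vee.
\end{equation}
To see this, write $X\otimes_{\Gamma_W}\Phi Y'=(X\otimes_{\Gamma_P}\Gamma_E)\otimes_{\Gamma_E}Y'$. The first factor is the Koszul complex of $X$ over the central polynomial subalgebra $\Sym(V^\vee[-2])$ of $\Gamma_P$. By self-duality of the Koszul complex and \eqref{eq:CE}, it is $\Pi^{\operatorname{rk}V}\rho X\otimes\det V^\vee$. Taking $X=\Phi Y$ gives \eqref{eq:pairing}.

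In particular $\langle Y,Y\rangle$ is a line bundle for every spinor object $Y$. Fix an orientation, and let $\widetilde S\to S$ be the stack of positive spinor objects $Y$ with a trivialization of $\langle Y,Y\rangle$. It is a $\mu_2$-gerbe; compare \cite{Ku}. Call a sheaf on $\widetilde S$ \emph{twisted} if $\mu_2$ acts on it by the sign character. For the universal $Y$, the functor $\mathcal Hom(Y,-)$ identifies $\cA^+$ with twisted coherent sheaves.

\begin{lemma}\label{lem:theta}
If $S$ is a scheme, there is a unique twisted class $\theta\in K_0(\Perf(\widetilde S))[1/2]$ of rank one with $\theta^2=1$.
\end{lemma}

\begin{proof}
A class of rank zero in $K_0(\Perf(S))$ vanishes on the members of a finite open cover, so it is nilpotent. Hence every class of rank one in $K_0(\Perf(S))[1/2]$ is a unit and has a unique square root of rank one. If $\theta$ and $\theta'$ are as in the statement, then $\theta\theta'$ is an untwisted square root of $1$ of rank one. So $\theta\theta'=1$ and $\theta=\theta'$.

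For existence it suffices to find any twisted class $\eta$ of rank one, and to put $\theta=\eta/\sqrt{\eta^2}$. If $S$ is affine, every torsion class in $H^2(S,\Gm)$ comes from an Azumaya algebra \cite{Gab}. So there is a twisted vector bundle $\mathcal V$ of some constant rank $n>0$, and we take $\eta=2^{1-n}[\bigwedge^{\mathrm{odd}}\mathcal V]$.

In general, suppose that $\theta$ exists over two open subsets. By uniqueness the two classes agree over the intersection. The $K$-theory of perfect complexes on $\widetilde S$ satisfies Zariski Mayer--Vietoris, by Thomason's localization theorem in the form of \cite[Thm.~A]{HR}. So the two classes come from a class on the union, and its twisted part has rank one. We conclude by induction on the size of an affine cover.
\end{proof}

Multiplication by $\theta$ is an equivalence $\K(\cA^+)[1/2]\simeq G(S)[1/2]$. Composing with \eqref{eq:plus} gives a canonical map
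\[
\nu\colon G(S,W)\longrightarrow G(S)[1/2].
\]
The map in Theorem~\ref{thm:intro-compare}(2) is $\nu\circ f^!$.

\subsection{Comparison with the pullback of Cao--Toda--Zhao}

Assume \cite[Setting~2.5]{CTZ}, with $E$ of even rank, and put $S=M_\cl$. The global resolution identifies $\cA(M,W_f)$ with $\Z/2$-graded coherent $\Cl(E)$-modules. Let $p$ be the projection to $S$ from the Grassmannian of positive maximal isotropic subspaces of $E$, with tautological bundle $\Lambda$.

For a Clifford module $Y$, put $Y_\Lambda=p^*Y/\Lambda\,p^*Y$. This functor is exact, because $\Cl(E)/\Lambda\Cl(E)$ is locally projective over $\Cl(E)$. Define $\nu_E\colon G_0(M,W_f)\to G_0(S)[1/2]$ by
\[
\nu_E[Y]=p_*\Big(\big([Y_\Lambda^{\mathrm{even}}]-[Y_\Lambda^{\mathrm{odd}}]\big)\cdot\sqrt{\det\Lambda}\Big)\cdot\sqrt{\det V^\vee},
\]
using the same square roots as in the definition of \eqref{eq:CTZ}.

\begin{remark}
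These square roots exist on schemes \cite[Lem.~5.1]{OT}. On a stack their existence is a condition: the sign character has no square root in $K_0(B\mu_2)\otimes\mathbb Q$. We regard it as part of the hypotheses for \eqref{eq:CTZ}. The map $f^!$ does not require it.
\end{remark}

\begin{prop}
The map \eqref{eq:CTZ} equals $\nu_E\circ f^!\circ\pi^*$. If $S$ is a scheme, then $\nu_E=\nu$ on $G_0(M,W_f)$.
\end{prop}

\begin{proof}
The group $K_0(\cX,\phi_\cX)$ is generated by coherent sheaves on the zero locus of $\phi_\cX$. Let $\cF$ be the pullback of such a sheaf to $Z$. Extend it to a coherent sheaf $\overline\cF$ on $\cZ$ without $t$-torsion.

Forget the weights. Then $\overline\cF$ is a sheaf on the schematic closure of $\{t\neq0\}$, which is the classical deformation to the normal cone \cite{HKR}. So $i^*\overline\cF=\overline\cF/t\overline\cF$ represents the specialization of $[\cF]$ in \cite[\S4.3]{CTZ}. The next two steps of their construction are the pullback $a^*$ and the pushforward $b_*$. Their class in $K_0(E,q_E)$ is therefore represented by the sheaf $\cG=b_*a^*i^*\overline\cF$.

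By \eqref{eq:formula}, Theorem~\ref{thm:spinor}(1) and Example~\ref{ex:explicit}, the class $f^![\cF]$ is that of the total cohomology of $\Cl(E)\otimes\cG$. The exact functor $(-)_\Lambda$ turns this into the cohomology of $(\Cl(E)/\Lambda\Cl(E))\otimes p^*\cG$. On the affine bundle of splittings $p^*E\cong\Lambda\oplus\Lambda^\vee$, we have $\Cl(E)/\Lambda\Cl(E)=\bigwedge^\bullet\Lambda^\vee$. Up to rescaling the differential, this is the Koszul factorization with which $\cG$ is tensored in \cite[\S5]{CTZ}. The remaining operations in their definition are those in the formula for $\nu_E$. This proves the first assertion.

Now let $S$ be a scheme, and let $Y$ be the universal positive spinor module of $\Cl(E)$ on $\widetilde S$. Then $\ell=Y_\Lambda$ is a twisted line bundle of even parity. We have
\[
p^*(Y\otimes_{\Cl(E)}Y)\cong\ell^2\otimes\det\Lambda.
\]
Indeed, both sides are $\det\Lambda^\vee$ for the module $\Cl(E)/\Cl(E)\Lambda$, and they change in the same way under twisting by a line bundle. By \eqref{eq:pairing}, $\ell^2\otimes\det\Lambda\otimes\det V^\vee$ is trivial. The uniqueness in Lemma~\ref{lem:theta} gives
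\[
p^*\theta=[\ell]\sqrt{\det\Lambda}\sqrt{\det V^\vee}.
\]
For $Y'\in\cA^+$ we have $Y'_\Lambda=p^*\mathcal Hom(Y,Y')\otimes\ell$. Hence $\nu_E[Y']=p_*p^*\nu[Y']=\nu[Y']$.
\end{proof}

\section{Examples and applications}

\subsection{Non-degenerate critical points}

Let $B$ be a smooth scheme, and let $M$ be a non-degenerate critical point at which $\phi$ vanishes. Then $\cD_f$ is given by the extended Rees algebra of the maximal ideal. The function $w=\phi/t^2$ satisfies Setting~\ref{setting}, and $W_f$ is the tangent space with the quadratic part of $\phi$. By \eqref{eq:formula}, $f^![\cF]=[\Psi(\operatorname{gr}\cF)]$ for every coherent sheaf $\cF$ on $Z$.

\begin{example}[Odd virtual dimension]\label{ex:odd}
Let $B=\mathbb A^1$ and $\phi=x^2$. The Clifford algebra has one simple graded module, namely itself, and $\Pi$ fixes it. So $G_0(M,W_f)=\Z/2$. By Example~\ref{ex:explicit}, $f^!$ sends the skyscraper sheaf at the origin to the generator. The map \eqref{eq:CTZ} is zero in this case.
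\end{example}

\begin{example}[A nodal cubic]\label{ex:node}
Let $\phi=y^2-x^2(1+x)$, let $M$ be the origin, and let $B$ be $\mathbb A^2$ with the other critical point removed. Then $G_0(M,W_f)=\Z$. The group $G_0(Z)$ is generated by $\cO_Z$ and by points. Every point has class zero, since it is the image of a point of the normalization $\mathbb A^1$. So the Grothendieck group of $\MF(B,\phi)$, which is the domain of \eqref{eq:CTZ}, vanishes.

Choose an \'etale map $l\colon B'\to B$, with a single point over the origin, on which $\sqrt{1+x}$ exists. Up to summands, both singularity categories are computed from complexes supported at the node \cite{Orl}. So $l^*$ is an equivalence on $\K$. On $B'$, the tangent cone of the branch $y=x\sqrt{1+x}$ is an isotropic line. By Example~\ref{ex:explicit}, $\Psi$ sends the structure sheaf of this line to a spinor module. Proposition~\ref{prop:bc} now shows that $f^!\colon\K_0(B,\phi)\to\Z$ is surjective.
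\end{example}

\subsection{Shifted cotangent bundles}

\begin{example}
Let $k\colon L\to B$ be any quasi-smooth morphism of Artin stacks, let $\phi=0$, and let $h\colon N=T^*_{L/B}[-2]\to B$. The zero section is a $0$-locked Lagrangian correspondence $N\leftarrow L\to B$. Its reduction \eqref{eq:lagcorr} identifies $G_0(N,W_h)$ with $G_0(L)$. For the identity of $B$, formula \eqref{eq:formula} gives $\id^![\cF]=[\cF]$. So Theorem~\ref{thm:funct} gives $h^![\cF]=[k^*\cF]$ for every coherent sheaf $\cF$ on $B$. Thus critical pullbacks extend virtual pullbacks also beyond the Deligne--Mumford case.
\end{example}

\subsection{Donaldson--Thomas theory of Calabi--Yau 4-folds}

\begin{corollary}\label{cor:CY4}
Let $M$ be a quasi-compact open substack of the derived moduli stack of coherent sheaves on a smooth projective Calabi--Yau 4-fold with a fixed volume form. Then $M$ has a canonical virtual class in $G_0(M,\mathbb T_M[1])$. These classes are compatible with restriction to open substacks.
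\end{corollary}

\begin{proof}
The stack $M$ is $(-2)$-shifted symplectic \cite{PTVV}. Over a point, such a form is canonically exact, that is, $0$-locked \cite{Park2}. Apply $f^!$, for $(B,\phi)=(\Spec\C,0)$, to the class of $\C$. For an open substack $M'$, apply Theorem~\ref{thm:funct} to $M'\leftarrow M'\to M$.
\end{proof}

\begin{corollary}\label{cor:Hilb}
Every relative Hilbert stack $M$ of a local log Calabi--Yau 4-fold as in \cite[Ex.~2.6(2)]{CTZ} has a critical pullback $\K(\cX,\phi_\cX)\to G(M,W_f)$. It refines the relative class of \cite{CTZ} whenever the latter is defined.
\end{corollary}

\begin{proof}
By \cite[Prop.~B.1]{CTZ}, these stacks satisfy all the hypotheses of that paper, except possibly the existence of a global resolution. In particular they satisfy Setting~\ref{setting}. Take $f^!\circ\pi^*$, and apply Theorem~\ref{thm:intro-compare}(3); in odd rank the relative class of \cite{CTZ} is zero.
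\end{proof}

\end{document}
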